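\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Computing the maximal abstract $3$-rigidity matroid\\ in deterministic polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
The generic $C_2^1$-cofactor matroid is the maximal abstract $3$-rigidity matroid, and Whiteley conjectured that it is the generic rigidity matroid of $3$-space. Clinch, Jackson and Tanigawa characterised it combinatorially. This placed its independence problem in $\mathrm{NP}\cap\mathrm{coNP}$, but left open whether the problem lies in $\mathrm{P}$. We give a deterministic polynomial-time algorithm for the rank and the closure of any graph in this matroid. The algorithm rests on a local-to-global theorem for cellular sheaves: if certain ranks cannot be increased by moving one or two points, then the first cohomology of the closure of the graph is detected on its copies of $K_5$, and the rank is already generic. The same theorem gives a short proof of maximality.
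\end{abstract}

\section{Introduction}\label{sec: intro}
A bar-joint framework is a structure made of bars of fixed length that can turn freely about their endpoints. When the joints are placed generically, whether the structure can be deformed depends on its graph alone \cite{AR}. The basic problem of combinatorial rigidity is to decide this efficiently from the graph.

In the plane, the problem is solved by the Geiringer-Laman theorem \cite{PG,Laman} and the resulting polynomial-time algorithms \cite{LY}. In $3$-space, the Maxwell count is not sufficient. Graver \cite{Graver} proposed to study all matroids that share the gluing properties of rigidity, called abstract rigidity matroids, and conjectured that generic rigidity is the freest of them. Whiteley \cite{Whiteley} found a second candidate in the theory of bivariate splines, the generic $C_2^1$-cofactor matroid, and conjectured that it coincides with generic rigidity in $\R^3$. Clinch, Jackson and Tanigawa proved that the cofactor matroid is the unique maximal abstract $3$-rigidity matroid \cite{CJT1}, and gave a min-max formula for its rank \cite{CJT2}. Their formula provides short certificates of dependence. It is a minimum over exponentially many objects, however, and the problem of evaluating it in polynomial time was left open in \cite{CJT2}. Evaluating the cofactor matrix at random points gives a randomised algorithm, so the question is an instance of Edmonds' problem of computing the rank of a symbolic matrix deterministically. See \cite{Lovasz,RW} for the place of rigidity in that problem.

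In this paper, we answer the question. Our main result, Theorem~\ref{thm: main}, is a deterministic polynomial-time algorithm that computes the rank and the closure of a graph in the generic $C_2^1$-cofactor matroid.

The algorithm also finds an optimal combinatorial certificate for the rank (Theorem~\ref{thm: certificate}). This certificate is valid in every abstract $3$-rigidity matroid, so a graph that the algorithm declares flexible is flexible in $\R^3$. The converse is Whiteley's conjecture, which we do not address. Our theorem shows that this conjecture implies that generic rigidity in $\R^3$ can be decided in deterministic polynomial time.

We work in the setting of Vermant \cite{Vermant}, who described the infinitesimal motions of the graph-of-groups realisations of \cite{SV} by cellular sheaves. There it is shown that the cohomology of these sheaves has its generic dimension on a Zariski open set, and generic independence is characterised when the stabilisers are $1$-dimensional. Euclidean $3$-space falls outside this characterisation: its stabilisers give $3$-dimensional subspaces of a $6$-dimensional space that meet pairwise in lines. Cofactor matrices come from sheaves with exactly this intersection pattern. For these sheaves, Theorem~\ref{thm: local} gives a sufficient condition, checkable in polynomial time, for a given placement of the vertices to attain the generic rank.

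The algorithm is a local search, in the spirit of Geelen's algorithms for matchings and matrix completion \cite{Geelen1,Geelen2}. It moves at most two points at a time, for as long as this increases the rank of one of polynomially many test graphs. The work lies in showing that it cannot stop too early. The constraints imposed by a vertex of degree five form a logarithmic differential in the position of that vertex. By taking residues, we classify the ways in which a $2$-extension can fail, without assuming that the other points are generic. Besides the expected ways there is just one, which comes from a pencil of conics and singles out one neighbour of the vertex. We then exclude it by moving a second point and by a discharging argument.

Several of these steps have predecessors. The two residue relations that we obtain extend Whiteley's X-replacement and vertex splitting arguments \cite{Whiteley}. The exceptional configuration corresponds to the star case of double V-replacement, which is excluded for generic placements in \cite{CJT1} by a long induction on special motions. Estimating the rank contribution of a vertex from the cliques in its neighbourhood follows \cite{CJT2,JJV}, and homological methods for splines go back to Billera \cite{Billera}. The proofs of our theorems do not rely on these results.

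\section{Cofactor sheaves}\label{sec: sheaves}

\subsection{Background on sheaves and cofactor matrices}
All graphs are simple, have their vertices in a fixed set $V$ of size $n$, and are identified with their edge sets. We write $K(X)$ for the complete graph on $X\subseteq V$, $\Gamma[X]$ for an induced subgraph, and $\Gamma-X$ for $\Gamma[V\setminus X]$. For $v\notin N$, we write $vN$ for the set of edges from $v$ to $N$. We often write $+$ for union, and omit the braces around singletons.

A cellular sheaf on a graph assigns a vector space to each vertex and each edge, and a linear restriction map to each incidence. Its coboundary map sends a family of vectors at the vertices to the differences of their restrictions along the edges. The kernel and the cokernel of this map are $H^0$ and $H^1$. See \cite[Section 2.1]{Vermant} for details.

A \emph{placement} $p$ assigns to each $v\in V$ a point $(x_v,y_v)\in\R^2$, which we identify with $p_v=(x_v,y_v,1)\in\R^3$. Put
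\[
\ell_{uv}(z)=\det(p_u,p_v,z),\qquad [uvw]=\ell_{uv}(p_w).
\]
Let $\V=\operatorname{Sym}^2\R^3$ and $S_v=p_v\cdot\R^3\leq\V$. The square $\ell_{uv}^2$ is a linear form on $\V$ that vanishes on $S_u$ and $S_v$.

\begin{definition}
The \emph{cofactor sheaf} $\mathcal{C}_p$ on a graph $\Gamma$ has $\mathcal{C}_p(v)=\V/S_v$ and $\mathcal{C}_p(uv)=\R$. Both restriction maps to the edge $uv$ are induced by $\ell_{uv}^2$.
\end{definition}

When the points are distinct, $\ker(\ell_{uv}^2)=S_u+S_v$, so this is the sheaf that \cite[Section 2.5]{Vermant} associates with the motion sheaf of the subspaces $S_v$. In suitable bases, its coboundary map is Whiteley's $C_2^1$-cofactor matrix. The row of the edge $uv$ in this matrix has the entries
\[
\big((x_u-x_v)^2,\ (x_u-x_v)(y_u-y_v),\ (y_u-y_v)^2\big)
\]
in the three columns of $u$, their negatives in the columns of $v$, and zeros elsewhere.

We regard this row as the vector $R_{uv}=-R_{vu}\in(\V^*)^V$ with component $\ell_{uv}^2$ at $u$ and $-\ell_{uv}^2$ at $v$. Let $\spn{\Gamma}$ be the span of the rows of $\Gamma$, and put
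\[
r_p(\Gamma)=\dim\spn{\Gamma}=|\Gamma|-\dim H^1(\Gamma,\mathcal{C}_p).
\]
We call a vector $(c_j)_{j\neq v}$ \emph{balanced} at $v$ if $\sum_j c_j\ell_{vj}^2=0$. A \emph{stress} of $\Gamma$ is a family of numbers $\omega_{uv}=-\omega_{vu}$, zero outside $\Gamma$, whose \emph{star} $\omega_v=(\omega_{vj})_j$ is balanced at every vertex $v$. Equivalently, $\sum_{uv\in\Gamma}\omega_{uv}R_{uv}=0$. Thus the stresses form the dual space of $H^1(\Gamma,\mathcal{C}_p)$. We write $N_\omega(v)=\{j:\omega_{vj}\neq0\}$.

\subsection{Definitions and statement of main theorem}
The \emph{generic rank} of $\Gamma$ is $r(\Gamma)=\max_p r_p(\Gamma)$. It is attained on a nonempty Zariski open set of placements, and it is the rank function of the generic $C_2^1$-cofactor matroid on $K(V)$. The \emph{generic closure} of $\Gamma$ consists of the pairs $e$ with $r(\Gamma+e)=r(\Gamma)$.

\begin{theorem}\label{thm: main}
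There is a deterministic algorithm that, given a graph $\Gamma$ on $n$ vertices, computes in time polynomial in $n$ the generic rank of $\Gamma$, its generic closure, and a placement $p$ with $r_p(\Gamma)=r(\Gamma)$. The coordinates of $p$ are positive integers bounded by a polynomial in $n$.
\end{theorem}

The following notions describe the placements at which the algorithm stops. A placement is in \emph{general position} if no three of its points lie on a line and no six lie on a conic. The \emph{$p$-closure} of $\Gamma$ consists of the pairs $uv$ with $R_{uv}\in\spn{\Gamma}$, and a graph is \emph{$p$-closed} if it equals its $p$-closure.

\begin{definition}\label{def: test}
A \emph{test} for a graph $F$ is a pair $(T,U)$, where $U$ is a set of at most two vertices, $T$ is a graph with $F-U\subseteq T\subseteq F$, and every vertex of $U$ has degree at most six in $T$. A placement $p$ is \emph{locally maximal} for $F$ if $r_q(T)\leq r_p(T)$ for every test $(T,U)$ and every placement $q$ that agrees with $p$ outside $U$.
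\end{definition}

\begin{theorem}\label{thm: local}
Let $p$ be in general position, let $F$ be $p$-closed, and suppose that $p$ is locally maximal for $F$. Then the restriction map
\[
H^1(F,\mathcal{C}_p)\longrightarrow\bigoplus_{Z}H^1(K(Z),\mathcal{C}_p),
\]
where $Z$ runs over the cliques of size five in $F$, is injective. Moreover, $r_p(F)=r(F)$.
\end{theorem}

\subsection{Basic observations}
For a set $Z$ of five vertices, no three of them collinear, define
\[
\omega^Z_{ij}=\prod_{k\in Z\setminus\{i,j\}}[ijk]^{-1}\qquad(i,j\in Z,\ i\neq j).
\]

\begin{lemma}\label{lem: basic}
The following hold whenever no three of the points involved are collinear.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\omega^Z$ is a stress of $K(Z)$.
\item The vectors that are balanced at $v$ and supported on $N$ form a space of dimension $\max(|N|-3,0)$. It is spanned by the stars $\omega^{A+v}_v$ with $A\subseteq N$ and $|A|=4$.
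\item $r_p(K(X))=3|X|-6$ for $|X|\geq3$. In particular, $\omega^Z$ spans the stresses of $K(Z)$.
\item In a $p$-closed graph, the union of two cliques with three common vertices is a clique.
\end{enumerate}
\end{lemma}
\begin{proof}
Antisymmetry of $\omega^Z$ is clear. The equation $\sum_j\omega^Z_{ij}\ell_{ij}^2=0$ concerns four vectors in the plane $\R^3/\R p_i$, and is homogeneous in each of them. In an affine coordinate it reads
\[
\sum_{j=1}^4\frac{(t-t_j)^2}{\prod_{k\neq j}(t_j-t_k)}=0,
\]
which holds because the third divided difference of a quadratic vanishes. This proves (1).

The squares of three pairwise non-proportional binary linear forms are a basis of the binary quadratic forms. This gives the dimension in (2). The stars of the sets $A$ that contain three fixed vertices of $N$ are linearly independent, so they form a basis.

For (3), start from a triangle and add the other vertices one at a time. By (2), three edges at the new vertex are independent modulo the earlier edges. By (1), the remaining edges at that vertex do not increase the rank. Finally, (1) shows that a $p$-closed graph containing nine edges of a $K_5$ contains the tenth, which gives (4).
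\end{proof}

We call a graph \emph{$K_5$-generated} at $p$ if its stresses are spanned by the stresses $\omega^Z$ of its cliques of size five. By duality, this is the injectivity in Theorem~\ref{thm: local}.

\begin{lemma}\label{lem: neighbourhood}
Let $p$ be in general position and let $F$ be $p$-closed. Let $h\in X\subseteq V$, and suppose that $F[Y]$ is $K_5$-generated for every $Y\subseteq X$. If
\[
\delta:=r_p(F[X])-r_p(F[X-h])\leq5,
\]
then the set of neighbours of $h$ in $F[X]$ has one of the following forms:
\begin{enumerate}[label=\textup{(\alph*)}]
\item at most $\delta$ vertices;
\item a clique of size at least four, together with at most $\delta-3$ further vertices;
\item two cliques of size at least four with one common vertex, in which case $\delta=5$.
\end{enumerate}
In particular, if $h$ has four pairwise non-adjacent neighbours in $F[X]$, then it has at most five neighbours there.
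\end{lemma}
\begin{proof}
Let $Q_1,\dots,Q_k$ be the maximal cliques of size at least four among the neighbours of $h$. Put $q_i=|Q_i|$ and $Y=\bigcup_iQ_i$, and let $b$ be the number of neighbours outside $Y$. By Lemma~\ref{lem: basic}(4), applied to the cliques $Q_i+h$, any two of the $Q_i$ share at most one vertex.

By rank-nullity, $\delta$ is the degree of $h$ minus the dimension of the space of stars at $h$ of stresses of $F[X]$. Every $K_5$ through $h$ lies in some $Q_i+h$, so Lemma~\ref{lem: basic}(2) gives
\begin{equation}\label{eq: delta}
\delta\geq b+|Y|-\sum_{i=1}^k(q_i-3).
\end{equation}
For $k=0,1,2$, this yields (a), (b), (c) respectively.

Suppose that $k\geq3$, and let $D=F[Y+h]$. This graph has at least $|Y|+\sum_i\binom{q_i}{2}$ edges. Each of its copies of $K_5$ lies in some $Q_i+h$, so its stress space has dimension at most $\sum_i\big(\binom{q_i+1}{2}-3q_i+3\big)$. As $D$ is not complete and $F$ is $p$-closed, we obtain
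\[
|Y|+\sum_i(2q_i-3)\leq r_p(D)\leq3(|Y|+1)-7.
\]
Hence $|Y|-\sum_iq_i\geq2-3k/2$. Now \eqref{eq: delta} gives $\delta\geq2+3k/2>5$, a contradiction.

The last assertion holds because, in cases (b) and (c), the neighbours are covered by three cliques.
\end{proof}

\subsection{Inductive constructions for cofactor sheaves}
We now determine when a new vertex of degree four or five creates a stress wherever it is placed. The other points need not be generic.

For a set $A$ of four vertices, no three of them collinear, define
\[
\mu_A(z)=\sum_{ij\in K(A)}\frac{R_{ij}}{[ijk]\,[ijl]\,\ell_{ij}(z)},\qquad\text{where }\{k,l\}=A\setminus\{i,j\}.
\]
If $v$ lies on none of the six lines spanned by $A$, then the stress $\omega^{A+v}$ gives
\begin{equation}\label{eq: mu}
\sum_{j\in A}\omega^{A+v}_{vj}R_{vj}=-\mu_A(p_v).
\end{equation}
We will use that the reciprocals of pairwise non-proportional linear forms are linearly independent, as one sees from their poles.

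Let $H$ be a graph with no edges at $v$, and let $N\subseteq V-v$. We say that $N$ is \emph{singular over $H$} at $p$ if $r_q(H+vN)<r_p(H)+|N|$ for every placement $q$ that agrees with $p$ outside $v$.

\begin{proposition}\label{prop: extension}
Suppose that $N$ is singular over $H$, and that no three points of $N$ are collinear. If $|N|=4$, then $R_{ij}\in\spn{H}$ for all $ij\in K(N)$. If $|N|=5$, let $s_{ij}=s_{ji}$ be the class of $\omega^N_{ij}R_{ij}$ modulo $\spn{H}$. Then one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the $s_{ij}$ span a space of dimension at most one;
\item for some set $A\subseteq N$ of size four, $s_{ij}=0$ for all $ij\in K(A)$;
\item the $s_{ij}$ span a space of dimension two, and one can write $N=\{1,2,3,4,h\}$ so that
\begin{equation}\label{eq: exceptional}
\begin{gathered}
s_{1h}=s_{2h}=s_{3h}=s_{4h}=0,\\
s_{12}=s_{34},\qquad s_{13}=s_{24},\qquad s_{14}=s_{23},\qquad s_{12}+s_{13}+s_{14}=0.
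\end{gathered}
\end{equation}
\end{enumerate}
\end{proposition}

In case (iii), we call $h$ the \emph{hub} and $\{1,2,3,4\}$ the \emph{rim}. The conditions \eqref{eq: exceptional} are invariant under permutations of the rim, and they imply that $s_{ij}\neq0$ for all six pairs in the rim.

\begin{proof}
Place $v$ at a point $z$ that lies on no line spanned by $N$. If $\sum_jc_jR_{vj}\in\spn{H}$, then the component at $v$ shows that $(c_j)$ is balanced. For $|N|=4$, Lemma~\ref{lem: basic}(2) and \eqref{eq: mu} therefore give $\mu_N(z)\in\spn{H}$ for all such $z$. The first assertion follows, since the functions $1/\ell_{ij}$ are linearly independent.

Let $N=\{1,\dots,5\}$. Since $\omega^N$ is a stress, $\sum_{ij}s_{ij}=0$. Consider the linear map
\[
L_z(a)=\sum_{ij\in K(N)}\frac{\ell_{ij}(a)}{\ell_{ij}(z)}\,s_{ij}\qquad(a\in\R^3).
\]
We have $L_z(z)=0$, and $L_z(p_k)$ is the class of $\mu_{N-k}(z)$. The stars belonging to $N-4$ and $N-5$ form a basis of the balanced vectors supported on $N$. So singularity and \eqref{eq: mu} show that $L_z(p_4)$ and $L_z(p_5)$ are linearly dependent. As $z,p_4,p_5$ is a basis of $\R^3$, the map $L_z$ has rank at most one. By homogeneity, $L_z(a)\wedge L_z(b)=0$ is then an identity of rational functions of $z\in\R^3$, for all $a$ and $b$.

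Take $a=p_3$, $b=p_2$ and $z=p_1+tp_2+\varepsilon p_3$. Multiplying by $\varepsilon$ and letting $\varepsilon\to0$ gives
\[
s_{12}\wedge\bigg(\frac{s_{13}+s_{14}+s_{15}}{t}+\sum_{kl\in\{34,35,45\}}\frac{s_{kl}}{t+[kl1]/[kl2]}\bigg)=0.
\]
The four poles are distinct, because no three points are collinear. Hence each residue vanishes. Put $\sigma_i=\sum_{j\neq i}s_{ij}$. By symmetry, we have shown that
\begin{align}
s_{ij}\wedge s_{kl}&=0\qquad\text{for disjoint pairs }ij,\ kl,\label{eq: X}\\
s_{ij}\wedge\sigma_i&=0\qquad\text{for all }i\neq j.\label{eq: S}
\end{align}

Suppose that (i) fails. By \eqref{eq: X}, we may assume that $s_{12}$ and $s_{13}$ are linearly independent. Then $\sigma_1=0$ by \eqref{eq: S}, and \eqref{eq: X} gives
\[
s_{45}=0,\qquad s_{34},s_{35}\in\R s_{12},\qquad s_{24},s_{25}\in\R s_{13}.
\]
It also shows that $s_{23}$ is a multiple of $s_{14}+s_{15}=-(s_{12}+s_{13})$, say $s_{23}=-\gamma(s_{12}+s_{13})$. From $\sum_{ij}s_{ij}=0$ and $\sigma_1=0$, we get
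\[
s_{34}+s_{35}=\gamma s_{12},\qquad s_{24}+s_{25}=\gamma s_{13}.
\]
It follows that $\sigma_2=(1-\gamma)s_{12}$ and $\sigma_3=(1-\gamma)s_{13}$.

If $\gamma\neq1$, then \eqref{eq: S} forces $s_{24}=s_{25}=s_{34}=s_{35}=0$. Thus $\gamma=0$ and $s_{23}=0$, and (ii) holds for $A=\{2,3,4,5\}$.

If $\gamma=1$, then $s_{12},s_{13},s_{23}$ are pairwise independent. The vectors $s_{14}$ and $s_{15}$ are multiples of $s_{23}$ with sum $s_{23}$. Exchanging $4$ and $5$ if necessary, assume that $s_{14}\neq0$. Then \eqref{eq: X} gives $s_{25}=s_{35}=0$, so $s_{24}=s_{13}$ and $s_{34}=s_{12}$. Finally, $s_{15}\wedge s_{24}=0$ gives $s_{15}=0$. This is (iii), with $h=5$.
\end{proof}

\subsection{Exceptional vertices}
Throughout this subsection, $p$ and $F$ satisfy the hypotheses of Theorem~\ref{thm: local}, and $\omega$ is a stress of $F$. Adjacency and cliques refer to $F$. We call a vertex $v$ \emph{exceptional} for $\omega$ if $|N_\omega(v)|\leq5$ and $N_\omega(v)$ is not a clique. The empty set counts as a clique.

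\begin{lemma}\label{lem: exceptional}
Let $v$ be exceptional for $\omega$, and let $N=N_\omega(v)$. Then $|N|=5$, and case \textup{(iii)} of Proposition~\ref{prop: extension} holds for $N$ over $F-v$. Moreover:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item if $\omega'$ is a stress of $F$ with $N_{\omega'}(v)\subseteq N$, then $\omega'_v$ is a multiple of $\omega_v$;
\item the hub is adjacent to every rim vertex, and no two rim vertices are adjacent;
\item $v$ is the only vertex adjacent to the hub and to three rim vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be a set of at most five neighbours of $v$ such that the rows of $vA$ are dependent modulo $\spn{F-v}$. Local maximality for the test $((F-v)+vA,\{v\})$ shows that $A$ is singular over $F-v$. If $|A|=4$, then $A$ is a clique, by Proposition~\ref{prop: extension} and because $F$ is $p$-closed. Since $|N|\geq4$ by Lemma~\ref{lem: basic}(2), it follows that $|N|=5$ and that $N$ is singular over $F-v$.

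The balanced vectors supported on $N$ form a plane. If (1) failed, all of them would be stars of stresses of $F$. Every subset of $N$ of size four would then be a clique, and so would $N$. This proves (1). By (1) and \eqref{eq: mu}, for every $A\subseteq N$ of size four we have
\begin{equation}\label{eq: nonzero}
\mu_A(p_v)\in\spn{F}\setminus\spn{F-v}.
\end{equation}
This excludes case (ii) of Proposition~\ref{prop: extension}. In case (i), every $s_{ij}$ would be a multiple of the class of $\mu_A(p_v)$, so $N$ would be a clique. Hence case (iii) holds. Write $N=\{1,2,3,4,h\}$ as there. Since $F$ is $p$-closed, $h$ is adjacent to the rim.

Let $\bar s_{ij}$ be the image of $s_{ij}$ modulo $\spn{F}$. These images span a space of dimension at most one by \eqref{eq: nonzero}, and they are not all zero because $N$ is not a clique. We may therefore regard them as real numbers. For $A=\{2,3,4,h\}$, the class of $\ell_{23}\ell_{24}\ell_{34}\,\mu_A$ modulo $\spn{F}$ is the quadratic form
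\[
\theta=[231]\,\bar s_{23}\,\ell_{24}\ell_{34}+[241]\,\bar s_{24}\,\ell_{23}\ell_{34}+[341]\,\bar s_{34}\,\ell_{23}\ell_{24}.
\]
It vanishes at $p_2,p_3,p_4$. By \eqref{eq: exceptional}, it is nonzero and vanishes at $p_1$. By \eqref{eq: mu}, it vanishes at $p_w$ for every vertex $w$ adjacent to all of $A$, and in particular at $p_v$.

A conic through five points, no three of them collinear, is irreducible. Hence $\bar s_{23},\bar s_{24},\bar s_{34}$ are all nonzero. With \eqref{eq: exceptional}, this proves (2). A vertex $w\neq v$ adjacent to all of $A$ would differ from $1$ by (2), and would give a sixth point on the conic. By the symmetry of the rim, this proves (3).
\end{proof}

The next lemma is the only place where two points are moved.

\begin{lemma}\label{lem: second point}
Let $v$ be exceptional for $\omega$, with hub $h$. Then $|N_\omega(h)|\geq7$, and no vertex of the rim is exceptional for $\omega$.
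\end{lemma}
\begin{proof}
Write $N=N_\omega(v)=\{1,2,3,4,h\}$. Suppose that $w\in N$ has $N_\omega(w)=M+v$, where $v\notin M$ and $|M|\leq5$. Put
\[
H=F-\{v,w\},\qquad T_0=H+wM,\qquad T=T_0+vN.
\]
Both $T_0$ and $T$ are tests with $U=\{v,w\}$. As $\omega$ is a stress of $T$ with a nonzero star at $v$, we have $r_p(T)\leq r_p(T_0)+4$.

We first show that the relations \eqref{eq: exceptional} persist when $w$ moves. Let $q$ be obtained from $p$ by moving $w$ to a point $z$. For $z$ in a Zariski open neighbourhood $O$ of $p_w$, no three points of $q$ are collinear, and $r_q(T_0+E)\geq r_p(T_0+E)$ for every set $E$ of pairs in the rim. Let $z\in O$. Local maximality gives $r_q(T_0)=r_p(T_0)$. It also shows that the rank of $T$ is at most $r_p(T_0)+4$ wherever $v$ is placed. Hence $N$ is singular over $T_0$ at $q$.

Since $T_0\subseteq F-v$, the six rows of the rim are nonzero modulo $\spn{T_0}$ at $p$, and they span a space of dimension at least two there. By the choice of $O$, the same holds at $q$. This rules out cases (i) and (ii) of Proposition~\ref{prop: extension}, and any hub other than $h$. We conclude that
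\begin{equation}\label{eq: persist}
\text{for every $z\in O$, case (iii) holds for $N$ over $T_0$ at $q$, with hub $h$.}
\end{equation}

Suppose now that $w=h$. Consider the vectors $(c_{ij})\in\R^6$, indexed by the pairs $i<j$ in the rim, such that
\[
\rho=\sum_{i<j}\frac{c_{ij}}{[ijk]\,[ijl]}\,R_{ij}\qquad(\{i,j,k,l\}=\{1,2,3,4\})
\]
lies in $\spn{T_0}$ at $p$. By \eqref{eq: persist}, they form a space of dimension four. Each such $\rho$ has zero component at $h$. Modulo $\spn{H}$, it is therefore a combination of the rows of $hM$ with a balanced vector of coefficients. These balanced vectors form a space of dimension at most two, so $\rho\in\spn{H}$ for some nonzero $(c_{ij})$.

This relation does not involve the position of $h$. At $q$, it gives $\sum c_{ij}\ell_{ij}(z)s_{ij}=0$ modulo $\spn{T_0}$. By \eqref{eq: persist}, the equalities
\[
c_{12}\ell_{12}+c_{34}\ell_{34}=c_{13}\ell_{13}+c_{24}\ell_{24}=c_{14}\ell_{14}+c_{23}\ell_{23}
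\]
hold on $O$, and hence identically. This linear form vanishes at the three diagonal points of the quadrangle $p_1p_2p_3p_4$, which are not collinear in the real projective plane. So the form is zero, and all the $c_{ij}$ vanish. This contradiction shows that $|N_\omega(h)|\geq7$.

Suppose next that $w=1$ and that $w$ is exceptional, so that $|M|=4$. Let $A=\{2,3,4,h\}$. At $q$, the class of $\mu_A(z)$ modulo $\spn{T_0}$ is $\sum_{ij\in K(A)}s_{ij}$, which is zero by \eqref{eq: persist}. Since $\mu_A(z)$ has zero component at $w$, Lemma~\ref{lem: basic}(2) and \eqref{eq: mu} show that it is a multiple of $\mu_M(z)$ modulo $\spn{H}$. Working modulo $\spn{H}$ from now on, we have the identity
\begin{equation}\label{eq: wedge}
\mu_M(z)\wedge\mu_A(z)=0.
\end{equation}
The edges $h2,h3,h4$ belong to $H$, so only the terms of $23$, $24$ and $34$ remain in $\mu_A$.

Choose two vertices $a,b\in M$ in the rim of $w$. They are not adjacent, so $R_{ab}\neq0$ modulo $\spn{H}$. They are adjacent to $1$, so neither lies in $\{2,3,4\}$. Hence $\ell_{23},\ell_{24},\ell_{34}$ restrict to pairwise non-proportional forms on the plane $\ell_{ab}=0$. Multiplying \eqref{eq: wedge} by $\ell_{ab}(z)$ and restricting to this plane gives $R_{ab}\wedge\mu_A(z)=0$ there. It follows that $R_{23},R_{24},R_{34}$ are all multiples of $R_{ab}$ modulo $\spn{H}$. This is impossible, since they span a space of dimension two modulo the larger space $\spn{F-v}$.
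\end{proof}

\subsection{Proof of Theorem~\ref{thm: local}}
We prove the following statement, which will be used again in Section~\ref{sec: applications}.

\begin{proposition}\label{prop: generated}
Under the hypotheses of Theorem~\ref{thm: local}, every induced subgraph of $F$ is $K_5$-generated at $p$.
\end{proposition}
\begin{proof}
Suppose not, and let $X$ be minimal such that $F[X]$ is not $K_5$-generated. Let $\mathcal{K}$ be the span of the stresses $\omega^Z$ of the cliques of size five in $F[X]$. Choose a set $B$ of edges whose rows form a basis of $\spn{F[X]}$, with $B\subseteq F[X]$. The stresses of the graphs $B+e$, for $e\in F[X]$, span the stresses of $F[X]$. So one such graph $J=B+e$ has a stress $\omega\notin\mathcal{K}$. By Lemma~\ref{lem: basic}(3), $|J|\leq3|X|-5$.

By minimality, a stress of $F[X]$ whose star vanishes at some vertex of $X$ belongs to $\mathcal{K}$. Therefore
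\begin{equation}\label{eq: star}
\text{for every $v\in X$, no element of $\mathcal{K}$ has the star $\omega_v$ at $v$.}
\end{equation}
By Lemma~\ref{lem: basic}(2), it follows that $N_\omega(v)$ is not a clique for any $v\in X$. By Lemma~\ref{lem: exceptional}, every vertex of $X$ has degree at least five in $J$.

Let $S$ be the set of vertices of degree five in $J$. It is nonempty, since $|J|<3|X|$. Every $v\in S$ is exceptional, and $N_\omega(v)$ is its whole neighbourhood in $J$. By Lemma~\ref{lem: second point}, its hub and its rim lie outside $S$.

We claim that
\begin{equation}\label{eq: span}
\spn{J-S}=\spn{F[X\setminus S]}.
\end{equation}
Let $f$ be an edge of $F[X\setminus S]$ outside $J$, and let $\omega'$ be a stress of $J+f$ that is nonzero on $f$. By Lemma~\ref{lem: exceptional}(1), $\omega'_v$ is a multiple of $\omega_v$ for each $v\in S$. After subtracting a multiple of $\omega$, we may assume that $\omega'_v=0$ for one $v\in S$. Then $\omega'\in\mathcal{K}$, and \eqref{eq: star} shows that $\omega'_v=0$ for every $v\in S$. Thus $\omega'$ is a stress of $(J-S)+f$ that is nonzero on $f$, which proves \eqref{eq: span}.

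For $h\in X\setminus S$, let $c(h)$ be the number of vertices of $S$ with hub $h$. Then
\[
\sum_{h\in X\setminus S}\big(\deg_J(h)-c(h)-6\big)=2|J|-6|X|<0.
\]
So some $h\in X\setminus S$ has $\deg_J(h)-c(h)\leq5$. Since $\deg_J(h)\geq6$, the vertex $h$ is a hub. Lemma~\ref{lem: second point} then gives $\deg_J(h)\geq7$, so $c(h)\geq2$. Let $v$ and $v'$ be two vertices of $S$ with hub $h$.

The vertex $h$ has degree at most five in $J-S$. By \eqref{eq: span}, deleting $h$ lowers the rank of $F[X\setminus S]$ by at most five. The rim of $v$ consists of four pairwise non-adjacent neighbours of $h$ in this graph. By the minimality of $X$, Lemma~\ref{lem: neighbourhood} applies to $X\setminus S$, and shows that $h$ has at most five neighbours there. The rims of $v$ and $v'$ therefore share three vertices. So $v'$ is adjacent to the hub and to three rim vertices of $v$, contradicting Lemma~\ref{lem: exceptional}(3).
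\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: local}]
Injectivity is dual to the statement that $F$ is $K_5$-generated. Choose cliques $Z_1,\dots,Z_m$ whose stresses form a basis of the stresses of $F$ at $p$, so that $m=|F|-r_p(F)$. The stresses $\omega^{Z_i}$ are rational functions of the placement, so they remain linearly independent on a Zariski open neighbourhood of $p$. This neighbourhood contains a placement at which $F$ has its generic rank. Hence $r(F)\leq|F|-m=r_p(F)\leq r(F)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}}
We make no attempt to optimise the exponents.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $V=\{1,\dots,n\}$, and start by placing the vertex $i$ at $(i,i^3)$. If three distinct points $(t,t^3)$ lie on a line, or six lie on a conic, then their parameters $t$ sum to zero. So this placement is in general position.

The algorithm proceeds in rounds. At the start of a round, it computes the $p$-closure $F$ of $\Gamma$ for the current placement $p$. It forms the list $\mathcal{L}$ consisting of $\Gamma$, the graphs $\Gamma+e$ for $e\in K(V)$, and the graphs $T$ of all tests for $F$. A test is determined by at most two vertices and at most six neighbours of each, so $|\mathcal{L}|=O(n^{14})$.

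Let $D=Cn^{15}$, where $C$ is a sufficiently large absolute constant. The algorithm examines every placement $q$ obtained from $p$ by moving at most two vertices to points of $\{1,\dots,D\}^2$. It looks for one in general position such that $r_q\geq r_p$ on all of $\mathcal{L}$, with strict inequality for at least one graph. If there is one, it replaces $p$ by $q$ and begins a new round. Otherwise it stops, and returns $r_p(\Gamma)$, $F$ and $p$.

We show first that the final placement is locally maximal for $F$. Suppose that a test $(T,U)$ violates Definition~\ref{def: test}. Treat the coordinates of the vertices in $U$ as variables, and multiply together the following nonzero polynomials:
\begin{itemize}
\item for each graph $T'\in\mathcal{L}$, a minor of order $r_p(T')$ of its cofactor matrix that is nonzero at $p$;
\item a minor of order $r_p(T)+1$ of the cofactor matrix of $T$ that does not vanish identically;
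\item the $O(n^6)$ determinants of order three and six that express general position.
\end{itemize}
Each minor has degree at most $6n$, so the product has degree less than $D$. It is therefore nonzero at some point with all coordinates in $\{1,\dots,D\}$. This point gives a placement that the algorithm would have accepted, a contradiction.

Theorem~\ref{thm: local} now applies, and gives
\[
r(\Gamma)\leq r(F)=r_p(F)=r_p(\Gamma)\leq r(\Gamma).
\]
Thus $r_p(\Gamma)=r(\Gamma)$, and $F$ is contained in the generic closure of $\Gamma$. For $e\notin F$, we have $r(\Gamma+e)\geq r_p(\Gamma+e)>r(\Gamma)$. So $F$ equals the generic closure, and the output is correct.

It remains to bound the running time. The integer
\[
\Phi=r_p(\Gamma)+\sum_{e\in K(V)}r_p(\Gamma+e)
\]
is $O(n^3)$, and none of its terms ever decreases. A move that leaves $\Phi$ unchanged leaves $F$ and $\mathcal{L}$ unchanged. It also increases $\sum_{T\in\mathcal{L}}r_p(T)$, which is $O(n^{15})$. Hence there are $O(n^{18})$ rounds. All coordinates remain in $\{1,\dots,D\}$, so each round consists of polynomially many rank computations for integer matrices with entries of $O(\log n)$ bits. Each of these takes polynomial time by Gaussian elimination \cite{Edmonds}.
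\end{proof}

\section{Applications to three-dimensional rigidity}\label{sec: applications}
\subsection{Optimal certificates}
Say that a graph $B$ \emph{percolates over} $\Gamma$ if a graph containing $\Gamma$ can be obtained from $B$ by repeatedly adding the only missing edge of a copy of $K_5$. The graph $B$ need not be a subgraph of $\Gamma$. A \emph{$K_5$-matroid} is a matroid on $K(V)$ in which every copy of $K_5$ is a circuit. Every abstract $3$-rigidity matroid is a $K_5$-matroid \cite{CJT1}.

The maximality statement below is the main theorem of \cite{CJT1}, and the formula is a form of the rank formula of \cite{CJT2}. What is new is that the minimum can be found in polynomial time.

\begin{theorem}\label{thm: certificate}
For every graph $\Gamma$,
\[
r(\Gamma)=\min\{|B| : B\subseteq K(V)\text{ percolates over }\Gamma\},
\]
and a graph $B$ attaining the minimum can be found in deterministic polynomial time. In particular, $\Gamma$ has rank at most $r(\Gamma)$ in every $K_5$-matroid.
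\end{theorem}
\begin{proof}
If $B$ percolates over $\Gamma$, then $B$ spans $\Gamma$ in every $K_5$-matroid. This includes the generic cofactor matroid, by Lemma~\ref{lem: basic}. It therefore suffices to construct such a graph $B$ with $|B|\leq r(\Gamma)$.

Compute the generic closure $F$ of $\Gamma$. A placement $p$ with algebraically independent coordinates is in general position and has $r_p=r$. So $F$ is $p$-closed and $p$ is locally maximal for it. By Proposition~\ref{prop: generated}, Lemma~\ref{lem: neighbourhood} applies to every $X\subseteq V$.

Let $X$ be nonempty. A basis of $F[X]$ has fewer than $3|X|$ edges, so some $h\in X$ has $\delta=r(F[X])-r(F[X-h])\leq5$. We find $h$ using Theorem~\ref{thm: main}. We can also list the maximal cliques of size at least three, since by Lemma~\ref{lem: basic}(4) each consists of a triangle and all its common neighbours.

Now select at most $\delta$ edges at $h$, according to the cases of Lemma~\ref{lem: neighbourhood}. In case (a), take all edges at $h$. In case (b), take three edges to the clique and the edges to the further vertices. In case (c), take the edge to the common vertex and two more edges to each clique. In each case, $F[X-h]$ together with the selected edges percolates over $F[X]$.

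Start with $X=V$, and repeat this step with $X-h$ in place of $X$ until no vertices remain. The selected edges form a graph that percolates over $F$. Their number is at most the sum of the values of $\delta$, which is $r(F)=r(\Gamma)$.
\end{proof}

\subsection{Euclidean rigidity and optimisation}
Let $r_3$ be the rank function of the generic rigidity matroid of bar-joint frameworks in $\R^3$. This is a $K_5$-matroid, and a graph on $n\geq3$ vertices is generically rigid in $\R^3$ exactly when $r_3(\Gamma)=3n-6$. Whiteley's conjecture \cite[Conjecture 10.3.2]{Whiteley} states that $r_3=r$. Jackson, Jord\'an and Vill\'anyi \cite{JJV} showed that it is equivalent to a conjecture made by Dress in 1987. Theorems~\ref{thm: main} and~\ref{thm: certificate} give the following at once.

\begin{corollary}\label{cor: Euclidean}
The upper bound $r(\Gamma)$ on $r_3(\Gamma)$ can be computed, together with a combinatorial certificate, in deterministic polynomial time. If Whiteley's conjecture holds, then $r_3$ can be computed, and generic rigidity in $\R^3$ can be decided, in deterministic polynomial time.
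\end{corollary}

Call a graph on $n\geq3$ vertices \emph{$C_2^1$-rigid} if $r(\Gamma)=3n-6$. Theorem~\ref{thm: main} supplies the independence oracle needed by the greedy algorithm and by the matroid union algorithm \cite[Chapters 40 and 42]{Schrijver}. This has the following unconditional consequence.

\begin{corollary}
Given a $C_2^1$-rigid graph with nonnegative rational edge weights, one can find in deterministic polynomial time a $C_2^1$-rigid spanning subgraph of minimum weight, and a largest family of edge-disjoint $C_2^1$-rigid spanning subgraphs.
\end{corollary}

\section{Examples}
\subsection{The pencil of conics}
Case (iii) of Proposition~\ref{prop: extension} cannot be repaired by choosing the position of the new vertex more carefully.

\begin{example}
Suppose that \eqref{eq: exceptional} holds, and let $f_1=\ell_{12}\ell_{34}$, $f_2=\ell_{13}\ell_{24}$ and $f_3=\ell_{14}\ell_{23}$. These are the three singular conics through the rim. The map $L_z$ is the value at $z$ of
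\[
s_{12}\,d\log(f_1/f_3)+s_{13}\,d\log(f_2/f_3).
\]
The three conics lie in a pencil, so $f_2/f_3$ is an affine function of $f_1/f_3$. The two differentials are therefore proportional, and $L_z$ has rank at most one for every $z$. This pencil is familiar as the source of the non-local resonance component of the braid arrangement; see \cite{FY} for the general relation between pencils and resonance.
\end{example}

\subsection{Rings of roofs}
The closure of a graph cannot be found just by completing copies of $K_5$.

\begin{example}
Arrange $k\geq7$ copies of $K_5$ in a cycle. Consecutive copies share an edge, called a hinge, and the $k$ hinges are pairwise disjoint. Call the resulting graph $F$, and let $\Gamma$ be obtained from it by deleting the hinges. This is the ring of roofs studied by Cheng, Sitharam and Streinu, who showed that it is independent in $\R^3$ and that its hinges are implied \cite{CSS}. As $\Gamma$ has $8k$ edges and $r_3\leq r$, we have $r(\Gamma)=8k$.

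Deleting one edge other than a hinge from each $K_5$ of $F$ gives a graph with $8k$ edges that percolates over $F$. So $r(F)=8k$, and every hinge lies in the generic closure of $\Gamma$. Yet $\Gamma$ contains no copy of $K_5$ minus an edge, so percolation from $\Gamma$ adds nothing. The algorithm finds the hinges by linear algebra at the placement $p$. Once they have been added, the copies of $K_5$ that certify the rank are present.
\end{example}

\end{document}
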